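\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\tf}{\textsc{f}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\ba}{\mathbf a}
\newcommand{\bi}{\mathbf i}
\newcommand{\sE}{\mathsf E}
\newcommand{\sd}{\mathsf d}
\newcommand{\sm}{\mathsf m}
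\newcommand{\ga}{\alpha}
\newcommand{\gb}{\beta}
\newcommand{\go}{\omega}
\newcommand{\gep}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}

\title[Sharp shift for the marginal $\gamma$-stable pinning model]{Sharp critical point shift for the marginal $\gamma$-stable pinning model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the pinning of a renewal with tail exponent $\ga$ by an environment with tail exponent $\gamma\in(1,2)$, in the marginal case $\ga=1-\gamma^{-1}$. Lacoin proved that the critical point is shifted by at least $\exp(-A\gb^{-2\gamma})$ and suggested that $\exp(-A\gb^{-\gamma})$ could be the true order. We show that the shift is $\exp(-(c+o(1))\gb^{-\gamma/2})$, and we compute $c$. We also prove that a shift occurs whatever slowly varying function is inserted in the renewal law, which disproves a conjecture of Lacoin and Sohier. Finally, for power-law renewals with $\ga<1/2$ and no assumption on the tail of the environment $\go$, we show that the critical point is unchanged at weak disorder if and only if $\go_+^{1/(1-\ga)}\log(1+\go_+)$ is integrable.
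\end{abstract}
\maketitle

\section{Introduction}

Renewal pinning is one of the few settings in which the prediction of Harris \cite{Harris} on the effect of weak disorder can be checked in full; see \cite{GB} for an introduction. For environments with light tails, weak disorder moves the critical point when the tail exponent $\ga$ of the renewal exceeds $1/2$, and does not when $\ga<1/2$. The marginal case $\ga=1/2$ was predicted to be relevant in \cite{DHV}, and this was proved in \cite{GLT}. Berger and Lacoin \cite{BL} then found both the exact criterion for relevance and the logarithmic asymptotics of the shift.

\medskip

If the environment has tail exponent $\gamma\in(1,2)$, the threshold moves to $\ga=1-\gamma^{-1}$, as shown by Lacoin and Sohier \cite{LS}. Lacoin \cite{L} proved that disorder is relevant at the threshold when the renewal law is a pure power. Related results are known for directed polymers \cite{Viv}, and scaling limits have been obtained for $\ga>1-\gamma^{-1}$ \cite{Gomez}. The two questions answered in \cite{BL} were left open for heavy tails:
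\begin{center}
How large is the marginal shift, and for which renewals does it occur?
\end{center}

We answer both. Neither answer is the one suggested by the finite variance case. The marginal regime turns out to be governed by the coalescence equation that Derrida and Retaux \cite{DR} introduced as a toy model of depinning, and the size of the shift is given by the blow-up time of one of its solutions.

\section{Model and results}

\subsection{Disordered pinning and phase transition}

Let $\tau=(\tau_n)_{n\ge0}$ be a recurrent renewal process on the integers, with $\tau_0=0$ and law $\bP$. We identify $\tau$ with its range. We always assume that
\begin{equation}\label{RV}
K(n):=\bP[\tau_1=n]=L(n)n^{-(1+\ga)},\qquad \ga\in(0,1),
\end{equation}
with $L$ slowly varying. The setting of \cite{L} is the special case
\begin{equation}\label{Kt}
K(n)\sim C_Kn^{-(1+\ga)},\qquad C_K>0.
\end{equation}
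The environment $(\go_n)_{n\ge0}$ is IID with law $\bbP$, and $\go$ also denotes a generic coordinate. We always assume that $\bbE[\go]=0$ and that $\go\ge-a$ almost surely for some $a\in(0,1)$. When stated, we also assume that
\begin{equation}\label{tail}
\bbP[\go\ge x]\sim C_{\bbP}x^{-\gamma}\quad(x\to\infty),\qquad \gamma\in(1,2),\quad C_{\bbP}>0.
\end{equation}
For $\gb\in(0,1]$ and $h\in\mathbb R$, we set $\xi_n:=1+\gb\go_n$ and
\[
Z_{N,h}:=\bE\Big[\ind_{\{N\in\tau\}}\prod_{n\in\tau\cap[1,N]}e^h\xi_n\Big].
\]
By superadditivity \cite[Chapter 4]{GB}, the free energy satisfies
\begin{equation}\label{super}
\tf(\gb,h):=\lim_{N\to\infty}\tfrac1N\bbE[\log Z_{N,h}]=\sup_{N\ge1}\tfrac1N\bbE[\log Z_{N,h}].
\end{equation}
It is non-negative and non-decreasing in $h$. The critical point is
$h_c(\gb):=\inf\{h:\tf(\gb,h)>0\}$.

We write $\bar K(x):=\bP[\tau_1>x]$, $u(n):=\bP[n\in\tau]$ and $\bar u(x):=\sup_{n\ge x}u(n)$. Karamata's theorem and Doney's renewal theorem \cite{Doney} give
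\begin{equation}\label{doney}
\bar K(n)\sim\frac{L(n)}{\ga n^{\ga}},\qquad \bar u(n)\sim u(n)\sim\frac{\ga\sin(\pi\ga)}{\pi L(n)}\,n^{\ga-1}.
\end{equation}
Under \eqref{Kt}, this reads $u(n)\sim c_un^{\ga-1}$ with $c_u:=\ga\sin(\pi\ga)/(\pi C_K)$.

\subsection{Disorder relevance and former results}

Jensen's inequality gives $h_c(\gb)\ge0$, and $0$ is the critical point of the pure model. In this paper, disorder is called \emph{relevant} if $h_c(\gb)>0$ for every $\gb\in(0,1]$, and \emph{irrelevant} if $h_c(\gb)=0$ for all small $\gb$.

\begin{theorema}[\cite{LS,L}]
Assume \eqref{Kt} and \eqref{tail}. Disorder is irrelevant if $\ga<1-\gamma^{-1}$ and relevant if $\ga\ge1-\gamma^{-1}$. If $\ga=1-\gamma^{-1}$, there is $A>0$ such that $h_c(\gb)\ge\exp(-A\gb^{-2\gamma})$, and $h_c(\gb)$ vanishes faster than any power of $\gb$.
\end{theorema}

It is suggested in \cite{L} that the exponent $2\gamma$ can be lowered to $\gamma$ and that this could be optimal. For general $K$ satisfying \eqref{RV}, it is conjectured in \cite[Section 2.5.1]{LS} that under \eqref{tail} disorder is relevant if and only if $\sum_nu(n)^\gamma=\infty$.

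\subsection{Main results}

Our main result gives the logarithmic asymptotics of the marginal shift.

\begin{theorem}\label{main}
Assume \eqref{Kt} and \eqref{tail}, with $\ga=1-\gamma^{-1}$. Then
\begin{equation}\label{sharp}
\lim_{\gb\to0+}\gb^{\gamma/2}\log h_c(\gb)=-\frac{\pi\ga}{\sqrt{2C_{\bbP}}}\left(\frac{\pi C_K}{\ga\sin(\pi\ga)}\right)^{\gamma/2}.
\end{equation}
\end{theorem}

The next result shows that the slowly varying function $L$ plays no role in the question of relevance.

\begin{theorem}\label{slow}
Assume \eqref{RV} and \eqref{tail}. Disorder is relevant if $\ga\ge1-\gamma^{-1}$, and irrelevant otherwise.
\end{theorem}

The new case is $\ga=1-\gamma^{-1}$. If $L(n)\sim\log n$, then $\sum_nu(n)^\gamma<\infty$ by \eqref{doney}, so the conjecture of \cite{LS} is false. Our last result removes the assumption \eqref{tail}. We set
\[
\gamma_c:=(1-\ga)^{-1}.
\]

\begin{theorem}\label{llogl}
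Assume \eqref{Kt} with $\ga<1/2$. Disorder is irrelevant if
\[
\bbE\big[\go_+^{\gamma_c}\log(1+\go_+)\big]<\infty,
\]
and relevant otherwise.
\end{theorem}

\begin{rem}
Here is the heuristic reason for the exponent $\gamma/2$. When a new peak of the environment is attached to a group of peaks, one logarithm comes from the sum of $u(n)^\gamma$ over its position. A second one comes from the ways of sharing a prescribed product between the heights. The effective coupling at scale $N$ is therefore $\gb^\gamma(\log N)^2$ rather than $\gb^\gamma\log N$. We do not compute the size of the shift when \eqref{Kt} fails.
\end{rem}

Theorems \ref{slow} and \ref{llogl} follow from two criteria that require only our standing assumptions. Let
\[
D(x):=\sum_{n\ge1}u(n)^{\gamma_c}\ind_{\{\bar u(n)x>1\}}.
\]
Since $u^{\gamma_c}$ is regularly varying with index $-1$, the non-decreasing function $D$ is slowly varying. Under \eqref{Kt} it is of order $\log x$.

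\begin{proposition}\label{rel}
If $\bbE[\go_+^{\gamma_c}D(\go_+)]=\infty$, disorder is relevant.
\end{proposition}

\begin{proposition}\label{irrel}
Suppose that for some $q\in(0,1)$ we have $\sup_nu(n)^q/\bar K(n)<\infty$ and $\bbE[\go_+^{1+q}\log(1+\go_+)]<\infty$. Then disorder is irrelevant.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{slow} and \ref{llogl}]
Assume \eqref{tail}. If $\ga\ge1-\gamma^{-1}$, then $\gamma_c\ge\gamma$, so $\bbE[\go_+^{\gamma_c}]=\infty$ and Proposition \ref{rel} applies. Otherwise Proposition \ref{irrel} applies with any $q\in(\gamma_c-1,\gamma-1)$. For Theorem \ref{llogl}, use the two propositions with $q=\gamma_c-1$.
\end{proof}

\subsection{Organization of the paper}

Section \ref{sec:cg} reduces lower bounds on $h_c(\gb)$ to finding patterns that are rare under $\bbP$ but typical after size biasing, and proves Proposition \ref{rel}. Section \ref{sec:low} constructs the patterns that give the lower bound in Theorem \ref{main}. They extend the pairs of peaks used in \cite{L} to groups of $O(|\log\gb|)$ peaks. Section \ref{sec:up} proves Proposition \ref{irrel} and the upper bound in Theorem \ref{main}, by renormalizing along a renewal trajectory.

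The constants $c,C>0$ may change from line to line. Standard facts on regular variation \cite{BGT} are used freely. In particular, there is $C_1$ such that
\begin{equation}\label{doubling}
\bar u(n/2)\le C_1u(n)\qquad\text{whenever }u(n)>0,
\end{equation}
and for $n,N\ge1$,
\begin{equation}\label{steps}
\bP[\tau_n>N]\le n\bar K(N)+\tfrac nN\bE[\tau_1;\tau_1\le N]\le Cn\bar K(N).
\end{equation}

\section{Fractional moments, coarse graining and change of measure}\label{sec:cg}

\subsection{A criterion in terms of patterns}

Let $\bQ$ be the following law of $(\tau,\go)$; we use the same letter for expectation. The renewal has law $\bP$. Given $\tau$, the $\go_n$ are independent, with law $(1+\gb x)\bbP[\go\in\dd x]$ for $n\in\tau$ and with their original law for $n\notin\tau$.

A \emph{chain} is a finite set of integers $n_1<\dots<n_k$ carrying positive marks $x_1,\dots,x_k$. A \emph{family} $\cF$ is a measurable, translation invariant set of chains. A set $I$ is an \emph{occurrence} of $\cF$ if, marked by $(\xi_n)_{n\in I}$, it belongs to $\cF$. Define
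\begin{align*}
\mu=\mu(\cF)&:=\sum_{I:\,\min I=0}\bbP[I\text{ is an occurrence}],\\
\rho_r=\rho_r(\cF)&:=\frac1r\,\bQ\big[\{\tau_0,\dots,\tau_{r-1}\}\text{ contains an occurrence}\big].
\end{align*}

\begin{proposition}\label{crit}
There is $C_0$, depending only on $K$, such that for all $\gb$, $\cF$ and $r\ge1$,
\[
0<\mu\le1/C_0\ \text{ and }\ \rho_r\ge C_0\bar K(1/\mu)\quad\Longrightarrow\quad h_c(\gb)\ge\tfrac14\bar K(1/\mu).
\]
\end{proposition}

\subsection{The coarse graining procedure}

The proof of Proposition \ref{crit} is a version of the fractional moment method of \cite{DGLT,Ton,GLT,BL,L}. Fix $\theta\in(0,1)$ with $(1+\ga/2)\theta>1$. We will choose $\eta\in(0,1)$ small depending on $K$, and then $C_0$ large depending on $\eta$. The constants $C$ below do not depend on $\eta$. Set
\[
\ell:=\lfloor\eta/(2\mu)\rfloor,\qquad h:=\bar K(2\ell)/4,\qquad B_i:=[i\ell,(i+1)\ell).
\]
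As $h\ge\frac14\bar K(1/\mu)$, it suffices to show that $\tf(\gb,h)=0$.

\emph{The penalization.} Let $\cA$ be the event that $[0,2\ell)$ contains an occurrence. Then $\bbP[\cA]\le2\ell\mu\le\eta$. Let $\bQ_x$ be the analogue of $\bQ$ for the renewal started at $x\in B_0$, and let $n:=\lceil\rho_r^{-1}\log(e/\eta)\rceil$. Disjoint groups of $r$ consecutive renewal points are IID up to translation. Hence, by \eqref{steps}, if $C_0$ is large,
\[
\bQ_x[\cA^c]\le(1-r\rho_r)^{\lfloor n/r\rfloor}+\bP[\tau_n>\ell]\le e^{1-n\rho_r}+Cn\bar K(\ell)\le2\eta.
\]
Let $g$ equal $\eta^{(1-\theta)/\theta}$ on $\cA$ and $1$ on $\cA^c$. Then $\bbE[g^{-\theta/(1-\theta)}]\le2$.

\emph{One step.} Let $\cN:=|\tau\cap[0,2\ell)|$, let $x'$ be the first point of $\tau$ in $[2\ell,\infty)$, and set
\[
\kappa(m):=\max_{x\in B_0}\bQ_x\big[e^{h\cN}g;\ x'\in B_m\big],\qquad m\ge2.
\]
We have $\bQ_x[\cN>j]\le(1-4h)^j$, so $\bQ_x[e^{2h\cN}]\le C$. By Cauchy--Schwarz,
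\[
\kappa(m)\le C\big(2\eta+\eta^{2(1-\theta)/\theta}\big)^{1/2}.
\]
For $m\ge3$, decomposing according to $\cN$ and using Potter's bounds gives
\[
\kappa(m)\le\sum_{j\ge0}e^{h(j+1)}(1-4h)^j\,\ell\max_{t\ge(m-2)\ell}K(t)\le Cm^{-1-\ga/2}.
\]
By dominated convergence we can choose $\eta$ so that $\sum_{m\ge2}\kappa(m)^\theta\le1/4$.

\emph{Summation.} Set $x_0=0$ and $i_0=0$. Let $x_{j+1}$ be the first point of $\tau$ to the right of $B_{i_j+1}$, and let $B_{i_{j+1}}$ be the block containing it. Let $k$ be the last index with $x_k\le N$. For each possible value $\bi$ of $(i_0,\dots,i_k)$, let $Z^{\bi}$ be the corresponding contribution to $\bE[\prod_{n\in\tau\cap[0,N]}e^h\xi_n]$. Then $(1-a)Z_{N,h}\le\sum_{\bi}Z^{\bi}$.

Let $G_{\bi}$ be the product over $j<k$ of the translates of $g$ to the disjoint intervals $B_{i_j}\cup B_{i_j+1}$. The strong Markov property at the points $x_j$ gives
$\bbE[G_{\bi}Z^{\bi}]\le C\prod_{j<k}\kappa(i_{j+1}-i_j)$, where $C$ accounts for the last segment. By H\"older's inequality,
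\[
\bbE[(Z^{\bi})^\theta]\le\bbE\big[G_{\bi}^{-\theta/(1-\theta)}\big]^{1-\theta}\,\bbE[G_{\bi}Z^{\bi}]^\theta\le C\prod_{j<k}2\kappa(i_{j+1}-i_j)^\theta .
\]
Summing over $\bi$ and using the subadditivity of $x\mapsto x^\theta$, we obtain $\sup_N\bbE[Z_{N,h}^\theta]<\infty$. Jensen's inequality then gives $\tf(\gb,h)=0$. \qed

\subsection{The proof of Proposition \ref{rel}}

Fix $\gb$, write $p=\gamma_c$, and let $B\ge C_1$ be large. The sets $\Xi_n:=\{x:\bar u(n)x>B\}$ decrease with $n$. Put
\[
v_n:=u(n)\bbE[\xi;\,\xi\in\Xi_n],\qquad m_n:=u(n)^p\,\bbE[\xi^p;\,\xi\in\Xi_n].
\]
By \eqref{doubling}, $m_n\ge(B/C_1)^{p-1}v_n$. Since $D$ is slowly varying, $\sum_nm_n=\bbE[\xi^pD(\xi/B)]=\infty$. We can therefore find $n_*$ such that
\[
\sum_{n<n_*}v_n\le\frac1{4C_1}\qquad\text{and}\qquad\sum_{n\le n_*}m_n>4^p.
\]
Indeed, if $\sum_nv_n\le1/(4C_1)$, any large $n_*$ will do. Otherwise we take the first index at which the partial sum of $(v_n)$ exceeds $1/(4C_1)$, which works if $B$ is large. Now choose $B'<\infty$ so that the set
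$\cS:=\{(n,x):n\le n_*,\ u(n)>0,\ x\in\Xi_n,\ x\le B'\}$ satisfies
\begin{equation}\label{mass}
\sum_n\bbE[(u(n)\xi)^p;\,(n,\xi)\in\cS]\ge4^p.
\end{equation}

Let $n\le n_*$ with $u(n)>0$. Given $n\in\tau$, the $\bQ$-probability that some $j\in\tau\cap[1,n)$ has $(j,\xi_j)\in\cS$ is at most
\[
\sum_{1\le j<n}\frac{u(j)u(n-j)}{u(n)}\bbE[\xi;\,\xi\in\Xi_j]\le2C_1\sum_{j<n}v_j\le\frac12 .
\]
Here we used \eqref{doubling}, and the inclusion $\Xi_j\subset\Xi_{n-j}$ for $j>n/2$. Consequently, the first pair $(n,\xi_n)\in\cS$ with $n\in\tau$ has a (defective) law at least $\frac12u(n)x\,\bbP[\xi\in\dd x]$ on $\cS$.

Consider the chains $n_0<\dots<n_k$ with $(n_i-n_{i-1},x_i)\in\cS$ for $1\le i\le k$. The product $\prod_{i=1}^ku(n_i-n_{i-1})x_i$ lies in $[1,(B')^k]$. By \eqref{mass} and the pigeonhole principle, there is $W\in[1,(B')^k]$ such that the family $\cF$ of those chains whose product lies in $[W,eW]$ satisfies
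\[
(eW)^p\mu\ge4^{pk}/(Ck).
\]
Take $r=kn_*+1$. Choosing the first pair in $\cS$ as above $k$ times in succession, and using the renewal property, we get $r\rho_r\ge2^{-k}W\mu$. Since $1-1/p=\ga$, this yields
\[
\rho_r\ge2^k\mu^\ga/(Ck^2).
\]
As $\rho_r\le1$, we have $\mu\to0$ when $k\to\infty$. We also have $\mu\ge e^{-Ck}$, so $\bar K(1/\mu)=e^{o(k)}\mu^\ga$. Thus Proposition \ref{crit} applies for large $k$. \qed

\section{The lower bound in Theorem \ref{main}}\label{sec:low}

In this section we work under the assumptions of Theorem \ref{main}. We set
\begin{equation}\label{defT}
q:=\gamma-1=\ga\gamma,\quad \sd:=\gamma c_u^\gamma,\quad T:=(\gamma C_{\bbP}\sd\gb^\gamma)^{-1/2},\quad s_*:=\pi/\sqrt2.
\end{equation}
Then \eqref{sharp} says that $\log h_c(\gb)\sim-qs_*T$ as $T\to\infty$.

\subsection{Reduction to two statements}

The \emph{weight} of a chain $I$ is
\[
w(I):=\prod_{i=1}^kx_i\prod_{i=1}^{k-1}u(n_{i+1}-n_i).
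\]
For a family $\cF$, let
\[
M_p(\cF):=\sum_{I:\,\min I=0}\bbE[w(I)^p;\ I\text{ is an occurrence}].
\]
Note that $M_1$ is the $\bQ$-expected number of occurrences that start at $0$ and are contained in $\tau$.

The \emph{profile} of a chain of positive weight is $\ba=(a_1,s_1,a_2,\dots,s_{k-1},a_k)$, where $a_i=\log x_i$ and $s_i=-\log u(n_{i+1}-n_i)$. We call the $s_i$ its \emph{costs}. For any real vector $\ba$ of this form and any nonempty $J=\{j_1<\dots<j_l\}\subset\{1,\dots,k\}$, put
\[
H_J(\ba):=\sum_{j\in J}a_j-\sum_{t=1}^{l-1}\ \max_{j_t\le i<j_{t+1}}s_i.
\]
The \emph{height} $H(\ba)$ is the value for $J=\{1,\dots,k\}$; for the profile of $I$ it equals $\log w(I)$. The \emph{margin} is the minimum of $H-H_J$ over nonempty proper subsets $J$, and is $+\infty$ if $k=1$.

\begin{proposition}\label{exist}
Given $\gep>0$, there are $c,C>0$ with the following property. For all small $\gb$, there exist $W$ with $T\le\log W\le(s_*+10\gep)T$ and a family $\cF$ such that, with $m:=cT/\log T$:
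\begin{itemize}
\item[(i)] each chain of $\cF$ has at most $k:=\lfloor C\log T\rfloor$ points and weight in $[W,eW]$;
\item[(ii)] each chain of $\cF$ has margin at least $m$ and costs at most $\log W-m$;
\item[(iii)] $M_\gamma(\cF)\ge T$.
\end{itemize}
\end{proposition}

\begin{proposition}\label{second}
For such a family and all small $\gb$, there is $r$ with $\rho_r(\cF)\ge M_1(\cF)/8$.
\end{proposition}

\begin{proof}[Proof of the lower bound in Theorem \ref{main}]
By (i) and (iii), $M_1\ge W\mu$ and $(eW)^\gamma\mu\ge T$. Hence
\[
1\ge\rho_r\ge W\mu/8\ge T^{1/\gamma}\mu^\ga/(8e).
\]
Thus $\mu\to0$ and Proposition \ref{crit} applies for small $\gb$. Since $\mu\ge W^{-\gamma}$, it gives $h_c(\gb)\ge cW^{-q}$. As $\gep$ is arbitrary, $\liminf T^{-1}\log h_c(\gb)\ge-qs_*$.
\end{proof}

\subsection{The proof of Proposition \ref{exist}}

We build profiles by gluing. Let $\ba$ and $\ba'$ have positive margins. Let $s$ be larger than all their costs and smaller than both heights. Then $(\ba,s,\ba')$ has height $H(\ba)+H(\ba')-s$, and its margin is at least
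\begin{equation}\label{glue}
\min\{\mathrm{margin}(\ba),\ \mathrm{margin}(\ba'),\ H(\ba)-s,\ H(\ba')-s\}.
\end{equation}
Indeed, if $J$ meets both parts, then $H_J$ is the sum of the corresponding quantities for the two parts, minus $s$. If $J$ lies in one part, then $H_J$ is at most the height of that part. Note also that $\ba$ and $\ba'$ can be recovered by cutting at the largest cost.

\begin{lemma}\label{volume}
The open subset of $\bigcup_k(0,\infty)^{2k-1}$ formed by the vectors with positive margin, all costs below $s_*$, and height in $(s_*+2\gep,s_*+3\gep)$ has infinite Lebesgue measure.
\end{lemma}

\begin{proof}
Let $\cO_1=(0,\infty)$. Let $\cO_k$ consist of all the gluings, with $s>0$, of an element of $\cO_i$ and an element of $\cO_{k-i}$, for $1\le i<k$. These vectors have positive margin by \eqref{glue}. Restrict Lebesgue measure to the elements of $\cO_k$ whose costs are all below $s$, and let $f_k(x,s)$ be the density of $H-s$ at $x>0$. Then $f_1=1$, and cutting at the largest cost $t$ gives
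\begin{equation}\label{rec}
f_k(x,s)=\sum_{i=1}^{k-1}\int_0^s\!\int_0^{x+s-t}f_i(y,t)f_{k-i}(x+s-t-y,t)\dd y\dd t.
\end{equation}
By induction, $f_k$ is a homogeneous polynomial of degree $2k-2$ with non-negative coefficients.

The recursion \eqref{rec} is the expansion of the Derrida--Retaux equation
\[
\partial_sf(x,s)=\partial_xf(x,s)+\int_0^xf(y,s)f(x-y,s)\dd y,\qquad f(x,0)=1.
\]
Its solutions that are exponential in $x$ were found in \cite{DR}; see also \cite{CDDS,HMP}. Let
\begin{equation}\label{Phi}
\Phi(s):=-2\log\cos(s/\sqrt2),\qquad |s|<s_*.
\end{equation}
Then $\Phi''=e^\Phi$ and $\Phi(0)=\Phi'(0)=0$, so $f(x,s)=\exp(\Phi(s)+x\Phi'(s))$ solves the equation. This function is analytic near the origin and invariant under $(x,s)\mapsto(-x,-s)$. Integrating the equation along the lines $x+s=\text{constant}$ shows that the homogeneous parts of the Taylor series of $f$ satisfy \eqref{rec}. They are therefore the $f_k$.

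In particular, $\sum_kf_k(0,s)$ is the Taylor series of $\cos^{-2}(s/\sqrt2)$, which diverges at $s=s_*$. Hence $\sum_kf_k(x,s_*)=\infty$ for every $x>0$. Integrating over $x\in(2\gep,3\gep)$ proves the lemma.
\end{proof}

\emph{The initial family.} By \eqref{tail} and integration by parts, for fixed $0<y<y'$,
\[
\bbE\big[\xi^\gamma;\ \log\xi\in[yT,y'T]\big]\sim\gamma C_{\bbP}\gb^\gamma T(y'-y)=\frac{y'-y}{\sd T}.
\]
By \eqref{doney}, when $s\to\infty$ and $s'-s\to\infty$,
\begin{equation}\label{gaps}
\sum_nu(n)^\gamma\ind_{\{s\le-\log u(n)<s'\}}\sim\sd(s'-s).
\end{equation}
The set in Lemma \ref{volume} contains a finite union $\cK$ of disjoint compact boxes with measure $|\cK|\ge100/\gep$. Let $\cF_0$ be the family of chains whose profile lies in $T\cK$. These chains have a bounded number of points and margin at least $cT$. Applying the two estimates above to each coordinate of each box, we get
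\begin{equation}\label{F0}
M_\gamma(\cF_0)\sim|\cK|/(\sd T).
\end{equation}

\emph{Doubling.} Let $\delta_j:=2^{-j}\gep T$ and $t_0:=(s_*+2\gep)T$. Choose $j_*$ with $3\log T\le2^{j_*}<6\log T$. For $j\le j_*$ we construct $\cF_j$ and $t_j$ so that the chains of $\cF_j$ have heights in $[t_j,t_j+\delta_j]$ and costs below $t_j-2\delta_j$. This holds for $j=0$.

Glue two chains of $\cF_j$ using any gap whose cost lies in $[t_j-2\delta_j,t_j-\delta_j)$. The resulting heights lie in $[t_j+\delta_j,t_j+4\delta_j]$. Split this interval into six intervals of length $\delta_{j+1}$. Let $[t_{j+1},t_{j+1}+\delta_{j+1}]$ be the one that contributes most to $M_\gamma$, and let $\cF_{j+1}$ be the corresponding family. Its costs are below $t_j-\delta_j\le t_{j+1}-2\delta_{j+1}$, as required.

Gluing is injective, and weights are multiplicative. So \eqref{gaps} gives
\[
M_\gamma(\cF_{j+1})\ge\tfrac1{12}\,\sd\delta_j\,M_\gamma(\cF_j)^2.
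\]
In terms of $R_j:=\sd\delta_jM_\gamma(\cF_j)/24$, this reads $R_{j+1}\ge R_j^2$. By \eqref{F0}, $R_0\ge e$ for large $T$, so $R_{j_*}\ge T^3$.

Finally, keep only the chains of $\cF_{j_*}$ whose height lies in the best unit interval $[\log W,\log W+1]\subset[t_{j_*},t_{j_*}+\delta_{j_*}]$. The resulting family $\cF$ has $M_\gamma(\cF)\ge cT^3/\delta_{j_*}^2\ge T$. We also have $t_0\le\log W\le t_0+8\delta_0$. The chains have $O(2^{j_*})$ points and costs below $\log W-2\delta_{j_*}$. By \eqref{glue}, their margin is at least $\min(cT,\delta_{j_*})$. \qed

\subsection{The proof of Proposition \ref{second}}

Let $r:=\lceil W^qe^{-qm/2}\rceil$. We will use repeatedly that $k\log T=o(m)$.

\emph{Regular trajectories.} Let $\cR$ be the event that
\begin{equation}\label{regular}
\sum_{i'<r,\ i'\ne i}\bar u(|\tau_i-\tau_{i'}|)^q\le T^4\qquad\text{for all }i<r.
\end{equation}
The parts $i'>i$ and $i'<i$ of this sum are each stochastically dominated by $\Sigma:=\sum_{i=1}^r\bar u(\tau_i)^q$. Since $\bar u(n)^q\le Cn^{-\ga}$,
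\[
\bE[\Sigma]\le\sum_{n\le r^{1/\ga}}u(n)\bar u(n)^q+r\,\bar u(r^{1/\ga})^q\le CT.
\]
For $i\le i'$ we have $\bar u(\tau_{i'})\le\bar u(\tau_{i'}-\tau_i)$. Expanding the power and ordering the indices therefore gives $\bE[\Sigma^n]\le n!\,(1+\bE[\Sigma])^n$. Hence $\bE[e^{c\Sigma/T}]\le2$, and a union bound gives $\bP[\cR^c]\le e^{-cT^3}$.

\emph{First moment.} Let $Y$ be the number of occurrences contained in $\tau$ that start at some $\tau_i$ with $i<r/2$. Then $\bQ[Y]\ge rM_1/2$. By (ii), all gaps in a chain of $\cF$ are at most $CW^\gamma$, so $Y\le e^{CT\log T}$. On the other hand, $M_1\ge(eW)^{-q}M_\gamma\ge e^{-CT}$. Thus
\begin{equation}\label{first}
\bQ[Y\ind_{\cR}]\ge rM_1/4.
\end{equation}
Suppose that $\cR$ holds and that $\tau_i$, with $i<r$, belongs to an occurrence. By (ii), each renewal point up to the next point of that occurrence is at a distance $n$ from $\tau_i$ with $\bar u(n)\ge e^m/W$. By \eqref{regular}, at most $T^4W^qe^{-qm}=o(r/k)$ of these points have index below $r$. So on $\cR$, all the occurrences counted by $Y$ lie in $\{\tau_0,\dots,\tau_{r-1}\}$.

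\emph{Second moment.} Define $\bar w$ like $w$, with $\bar u$ in place of $u$. If $J$ is a nonempty proper subset of an occurrence, then by \eqref{doubling} and (ii),
\begin{equation}\label{sub}
\bar w(J)\le C_1^ke^{H_J}\le We^{-m/2}.
\end{equation}
Moreover, all the marks of an occurrence are at most $eW$.

Condition on $\tau\in\cR$ and on the marks of an occurrence $I\subset\{\tau_0,\dots,\tau_{r-1}\}$. We bound the expected number of other occurrences $I'$ in that set, according to $J=I\cap I'$. The marks on $I'\setminus J$ are independent of the conditioning, and each satisfies
\[
\bQ[\xi_{\tau_0}^q;\,\xi_{\tau_0}\le eW]=\bbE[\xi^\gamma;\,\xi\le eW]\le C.
\]
Adding a site $x$ to a nonempty set $J'$ multiplies $\bar w$ by at most $C\xi_x\bar u(\mathrm{dist}(x,J'))$, because $\bar u(n/2)\le C\bar u(n)$. If $|J'|\le k$, then \eqref{regular} bounds the sum of $\bar u(\mathrm{dist}(x,J'))^q$ over the available sites $x$ by $kT^4$.

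If $J\ne\emptyset$, it is a proper subset of $I$ or of $I'$. So by \eqref{sub}, when $I'$ is an occurrence,
\[
1\le e^{-qm/2}\big(\bar w(I')/\bar w(J)\big)^q.
\]
Adding the sites of $I'\setminus J$ one at a time, we see that these $I'$ contribute at most $2^ke^{-qm/2}\sum_{l\le k}(CkT^4)^l$.

If $J=\emptyset$, we use $1\le(\bar w(I')/W)^q$ and choose the first site in at most $r$ ways. These $I'$ contribute at most $CrW^{-q}\sum_{l\le k}(CkT^4)^l$.

Both contributions tend to $0$. Hence $\bQ[Y^2\ind_{\cR}]\le2\bQ[Y\ind_{\cR}]$. By Cauchy--Schwarz and \eqref{first},
\[
r\rho_r\ge\bQ[Y\ge1,\ \cR]\ge\tfrac12\bQ[Y\ind_{\cR}]\ge rM_1/8. \qed
\]

\section{Upper bounds on the critical point}\label{sec:up}

\subsection{Reduction to an entropy estimate}

Let $Z^{\rm f}_{N,h}$ be defined like $Z_{N,h}$ but without the constraint $N\in\tau$. Write $Z^{\rm f}_N=Z^{\rm f}_{N,0}$, so that $\bbE[Z^{\rm f}_N]=1$. The following criterion is a variant of the arguments in \cite{Lmart,LS}.

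\begin{lemma}\label{entropy}
There are $C$ and $N_0$, independent of $\gb$, such that if $N\ge N_0$ and $\bbE[Z^{\rm f}_N\log Z^{\rm f}_N]\le1/32$, then $h_c(\gb)\le C\bar K(N)\log N$.
\end{lemma}

\begin{proof}
Pinsker's inequality gives $\bbE|Z^{\rm f}_N-1|\le1/4$. By \eqref{steps}, for $n=\lfloor c/\bar K(N)\rfloor$ the event $E=\{\tau_n\le N\}$ has probability at least $3/4$. Let $\bP^\go_N$ be the Gibbs measure with normalization $Z^{\rm f}_N$. Since $\bbE[Z^{\rm f}_N\bP^\go_N[E]]=\bP[E]$, we get $\bbE[\bP^\go_N[E]]\ge1/2$. For $h\ge0$, Jensen's inequality and the bound $Z^{\rm f}_N\ge\bar K(N)$ then give
\[
\bbE[\log Z^{\rm f}_{N,h}]\ge\log\bar K(N)+hn/2.
\]
Jumping to $2N$ from the last renewal point in $[0,N]$ shows that
\[
Z_{2N,h}\ge(1-a)\,Z^{\rm f}_{N,h}\min_{N\le t\le2N}K(t).
\]
By \eqref{super}, $2N\tf(\gb,h)\ge hn/2-C\log N$, and the lemma follows.
\end{proof}

\subsection{Renormalization along the renewal}

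We shall use the identity
\begin{equation}\label{logrep}
\log(1+x)=\int_0^\infty\frac{x\wedge z}{(1+z)^2}\dd z,\qquad x\ge0.
\end{equation}
Let $\zeta\ge0$ be a random variable such that
\begin{equation}\label{dom}
\bbE[\xi\,(\xi\wedge z)]\le\sE[(1+\zeta)\wedge z]\qquad\text{for all }z>0.
\end{equation}
Attach IID copies $\zeta_n$ of $\zeta$ to the points of $\tau$, and let $\sE$ denote expectation over $\tau$ and these copies.

Fix a large integer $R$, and set $r_0=0$ and $r_j=R^j$ for $j\ge1$. A \emph{$j$-cluster} is a maximal run of consecutive points of $\tau$ whose gaps are at most $r_j$. Let $\cC_j$ be the $j$-cluster of the origin, and set
\[
X_j:=\sum_{k\ge1}\ \sum_{\substack{n_1<\dots<n_k\\ n_i\in\cC_j}}\ \prod_{i=1}^k\zeta_{n_i}\prod_{i=1}^{k-1}\bar u(n_{i+1}-n_i).
\]
In particular, $X_0$ has the law of $\zeta$.

\begin{lemma}\label{spine}
For $J\ge1$ and $N=r_J$,
\[
\bbE[Z^{\rm f}_N\log Z^{\rm f}_N]\le\sum_{j<J}\sE\big[\log(1+\bar u(r_j)X_{j+1})\big].
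\]
\end{lemma}

\begin{proof}
The left side equals $\bQ[\log Z^{\rm f}_N]$. As in \cite{Bir,LS}, we average over the environment outside $\tau$ by Jensen's inequality. This gives the upper bound
\[
\bQ\Big[\log\bE'\Big[\prod_{n\in\tau\cap\tau'\cap[1,N]}\xi_n\Big]\Big],
\]
where $\bE'$ integrates an independent renewal $\tau'$. The argument of the logarithm is affine in each $\xi_n$, with non-negative coefficients. By \eqref{logrep} and \eqref{dom}, replacing the $\xi_n$ one by one with $1+\zeta_n$ can only increase the expectation.

Now expand the product. We obtain the sum of $\prod_i u(n_i-n_{i-1})\zeta_{n_i}$ over all subsets $\{n_1<\dots<n_k\}$ of $\tau\cap[1,N]$, with $n_0=0$. Such a subset lies in $\cC_J\setminus\cC_0$. Split it into its intersections with the sets $\cC_{j+1}\setminus\cC_j$. The step entering $\cC_{j+1}\setminus\cC_j$ is longer than $r_j$. So the sum is at most $\prod_{j<J}(1+\bar u(r_j)X_{j+1})$.
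\end{proof}

The successive $j$-clusters are IID up to translation. They are independent of the gaps that separate them, which are IID with the law of $\tau_1$ given $\tau_1>r_j$. Let $X_j^{(i)}$ be the copy of $X_j$ carried by the $i$-th cluster, and let $S_i$ be the sum of the first $i-1$ separating gaps. The number $G$ of $j$-clusters in $\cC_{j+1}$ is the index of the first separating gap larger than $r_{j+1}$. It is geometric with mean
\[
\sm_j:=\bar K(r_j)/\bar K(r_{j+1}).
\]
For large $R$, we have $2\le\sm_j\le C$ for all $j$, with $C$ depending on $R$. Since $\bar u$ is non-increasing,
\begin{equation}\label{RG}
X_{j+1}\le\sum_{k\ge1}\ \sum_{1\le i_1<\dots<i_k\le G}\ \prod_{l=1}^kX_j^{(i_l)}\prod_{l=1}^{k-1}\bar u(S_{i_{l+1}}-S_{i_l}).
\end{equation}

\subsection{The proof of Proposition \ref{irrel}}

We use a Lyapunov functional, in the spirit of the subcriticality criterion of \cite{CEGM} for recursions of Derrida--Retaux type. Let $\zeta$ have the law of $\gb(\go_0)_+$ under $\bQ$, so that \eqref{dom} holds. By assumption, we can fix $C$ so that $\lambda_j:=C\bar K(r_j)^{1/q}\ge\bar u(r_j)$ for all $j$. Set $Y_j:=\lambda_jX_j$ and $x\oplus y:=x+y+xy$. Then \eqref{RG} implies
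\begin{equation}\label{oplus}
\sm_j^{1/q}Y_{j+1}\le Y_j^{(1)}\oplus\dots\oplus Y_j^{(G)}.
\end{equation}
Define the concave increasing functions
\[
\varphi(y):=y\wedge y^q,\qquad\psi(y):=\int_0^1\varphi(ty)\,t^{-1-q}\dd t=\varphi(y)\Big(\frac1{1-q}+\log_+y\Big).
\]
A change of variables and the inequality $\varphi(ty)\ge t\varphi(y)$ for $t\le1$ give
\begin{equation}\label{gain}
\sm_j\,\psi(\sm_j^{-1/q}y)\le\psi(y)-\varphi(y)/2.
\end{equation}
We also have
\begin{align*}
1+\varphi(x\oplus y)&\le(1+\varphi(x))(1+\varphi(y)),\\
\psi(x\oplus y)&\le\psi(x)(1+\varphi(y))+\psi(y)(1+\varphi(x)).
\end{align*}
If $y\le1$, these follow from concavity by writing $x\oplus y=x(1+y)+y$, and the case $x\le1$ is symmetric. If $x,y\ge1$, they follow from subadditivity and the explicit formulas.

Let $A_j:=\sE[\psi(Y_j)]$ and $B_j:=\sE[\varphi(Y_j)]\le A_j$. By induction, the expectation of $\psi$ evaluated at an $\oplus$-sum of $n$ independent copies of $Y_j$ is at most $nA_j(1+B_j)^{n-1}$. The right side of \eqref{oplus} is at least $Y_j^{(1)}$, so \eqref{gain} yields
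\[
A_{j+1}\le\frac{A_j\,\sE[G(1+B_j)^{G-1}]-B_j/2}{\sm_j}=\frac{A_j}{(1-(\sm_j-1)B_j)^2}-\frac{B_j}{2\sm_j}
\]
whenever $(\sm_j-1)B_j<1$. If $A_0$ is small enough, it follows inductively that $A_{j+1}\le A_j-cB_j$. Hence $\sum_jB_j\le CA_0$.

Since $\log(1+\bar u(r_j)X_{j+1})\le C\varphi(Y_{j+1})$, Lemma \ref{spine} bounds the entropy by $CA_0$, uniformly in $J$. By the moment assumption and dominated convergence,
\[
A_0=\bbE[(1+\gb\go)\psi(\lambda_0\gb\go_+)]\longrightarrow0\qquad(\gb\to0).
\]
For small $\gb$ we can thus apply Lemma \ref{entropy} with $N=r_J\to\infty$, which gives $h_c(\gb)=0$. \qed

\subsection{The upper bound in Theorem \ref{main}}

We return to the assumptions of Theorem \ref{main} and the notation \eqref{defT}. We follow both the amplitude and the exponent of the tail of $X_j$ through \eqref{RG}.

For $p\in(0,1)$, let $\Pi_p\ge1$ be a random variable that exceeds $x$ with probability $(1-p)x^{-p}$ for $x\ge1$. Then $\sE[\Pi_p\wedge z]=z\wedge z^{1-p}$. At level $j$, let
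\[
V_j(n):=\sum_{i\ge2}\bP[i\le G,\ S_i=n].
\]
This measure has total mass $\sm_j-1$ and is supported on $n>r_j$.

\begin{lemma}\label{onestep}
Let $0<p'<p<1$ and $\sigma>0$, and suppose that $\sE[X_j\wedge z]\le\sigma^pz^{1-p}$ for all $z>0$. Assume that $y_n:=\sigma\bar u(n)\le1$ for $n>r_j$, and that
\[
p(1-p')\sum_nV_j(n)y_n^{p'}\le p-p',\qquad\kappa:=\sum_nV_j(n)y_n^{p'}\Big(1+\log\frac1{y_n}\Big)<1.
\]
Then, for all $z>0$,
\[
\sE[X_{j+1}\wedge z]\le\frac{\sm_j}{1-\kappa}\,\sigma^{p'}z^{1-p'}.
\]
\end{lemma}

\begin{proof}
Let $\Pi_p$ and $\Pi_{p'}$ be independent. For $0<y\le1\le z$, integrating first over $\Pi_{p'}$ gives
\begin{align*}
\sE[(y\Pi_p\Pi_{p'})\wedge z]&=y^{p'}z^{1-p'}\Big(1+p'(1-p)\frac{1-(y/z)^{p-p'}}{p-p'}\Big)\\
&=\frac{p(1-p')y^{p'}z^{1-p'}-p'(1-p)y^pz^{1-p}}{p-p'}.
\end{align*}
Therefore, for $z\ge1$,
\begin{equation}\label{AB}
\sum_nV_j(n)\,\sE[(y_n\Pi_p\Pi_{p'})\wedge z]=Az^{1-p'}-Bz^{1-p},
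\end{equation}
where $A$ and $B$ do not depend on $z$. We have $A\le1$ by assumption, and $A-B\le\kappa$ by the first formula with $z=1$.

Let $U_i^{[k]}$ be $\sigma^{-1}$ times the sum of the terms in \eqref{RG} that start at index $i$ and involve at most $k$ clusters. Put $X:=X_j^{(1)}/\sigma$. Then
\[
U_1^{[k+1]}=X+\sum_{i=2}^GX\,y_{S_i}\,U_i^{[k]}.
\]
Given $i\le G$ and $S_i$, the variables $X$ and $U_i^{[k]}$ are independent, and the latter has the law of $U_1^{[k]}$.

Let $\chi:=(1-\kappa)^{-1}$. We claim that $\sE[U_1^{[k]}\wedge z]\le\chi\,\sE[\Pi_{p'}\wedge z]$ for all $z>0$ and all $k$. This is trivial if $k=0$ or $z\le1$. Assume it for $k$ and let $z\ge1$. We use the subadditivity of $x\mapsto x\wedge z$. In each product we then replace $X$ by $\Pi_p$ and $U_i^{[k]}$ by $\Pi_{p'}$, which is allowed because $(tx)\wedge z=t(x\wedge(z/t))$. By \eqref{AB},
\[
\sE[U_1^{[k+1]}\wedge z]\le(1-\chi B)z^{1-p}+\chi Az^{1-p'}\le\chi z^{1-p'},
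\]
since $1-\chi B\le\chi(1-A)$ and $z^{1-p}\le z^{1-p'}$. This proves the claim. To conclude, let $k\to\infty$ and use $X_{j+1}/\sigma\le\sum_{i\le G}U_i^{[\infty]}$ together with subadditivity.
\end{proof}

The next lemma identifies the constant in the recursion. Let
\[
\Delta:=\gamma^{-1}\log R,\qquad\Lambda_j(p):=\sum_nV_j(n)\big(\bar u(n)\bar K(r_j)^{-1/q}\big)^p.
\]

\begin{lemma}\label{links}
For fixed $R$, the quantity $\Lambda_j(p)$ is bounded uniformly in $j\ge0$ and $p\in(0,1)$. It has a limit as $j\to\infty$ and $p\to q$. This limit is at most $(1+o(1))\sd\Delta$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Boundedness follows from $\sm_j\le C$ and $\bar u(r_j)\le C\bar K(r_j)^{1/q}$. After rescaling by $r_j$, the measure $V_j$ converges weakly to $V=\sum_{l\ge1}\nu^{*l}$, where $\nu(\dd x)=\ga x^{-1-\ga}\ind_{[1,R]}(x)\dd x$. By \eqref{doney}, the limit of $\Lambda_j(p)$ is
\[
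\frac{\ga c_u^q}{C_K}\int x^{-\ga}V(\dd x)=\frac{\ga c_u^q}{C_K\Gamma(\ga)}\int_0^\infty t^{\ga-1}\frac{\hat\nu(t)}{1-\hat\nu(t)}\dd t,
\]
where $\hat\nu(t)\le e^{-t}$ is the Laplace transform of $\nu$. We have
\[
1-\hat\nu(t)\ge\max\Big(R^{-\ga},\ \int_1^\infty(1-e^{-tx})\ga x^{-1-\ga}\dd x\Big),
\]
and the last integral is equivalent to $\Gamma(1-\ga)t^\ga$ as $t\to0$. Use the first bound for $t\le1/R$ and the second for $t>1/R$. The limit is then at most
\[
(1+o(1))\frac{\ga c_u^q\log R}{C_K\Gamma(\ga)\Gamma(1-\ga)}=(1+o(1))\,c_u^\gamma\log R=(1+o(1))\,\sd\Delta. \qedhere
\]
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{main}]
Fix a small $\gep>0$ and set
\[
\vartheta:=\frac{1+\gep}{q(1-q)\sd T^2}=(1+\gep)\frac{\gamma C_{\bbP}\gb^\gamma}{q(1-q)}.
\]

\emph{The initial condition.} For small $\gb$, we claim that \eqref{dom} holds with $\zeta=\vartheta^{1/q}\Pi_q$. It suffices to show that $\bbE[\xi((\gb\go)\wedge t)]\le\vartheta t^{1-q}$ for all $t>0$. With $y=t/\gb$, and since $\bbE[\go]=0$,
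\[
\bbE[\xi((\gb\go)\wedge t)]=\gb^2\bbE[\go(\go\wedge y)]-\gb\,\bbE[(\go-y)_+].
\]
By \eqref{tail}, $\bbE[\go(\go\wedge y)]\sim\gamma C_{\bbP}y^{1-q}/(q(1-q))$ as $y\to\infty$. This gives the bound for $y\ge y_0(\gep)$. For $y\le y_0$, the right side is negative when $\gb$ is small.

\emph{One step.} Let $\cH_j(\phi,b)$ be the statement that, for all $z>0$,
\[
\sE[X_j\wedge z]\le z\min\{1,(\sigma/z)^p\},\qquad\text{where }p=q-\frac bT,\quad\sigma=\Big(\frac{\vartheta e^\phi}{\bar K(r_j)}\Big)^{1/q}.
\]
Then $\cH_0(0,0)$ holds, and $\cH_j(\phi,b)$ becomes weaker as $\phi$ or $b$ increases.

Let $\phi$ and $b<b'$ range over a fixed bounded subset of $[0,\infty)$, and put $p'=q-b'/T$. In the notation of Lemma \ref{onestep}, we have $y_n\le CT^{-2/q}$ for $n>r_j$. Uniformly in $j$, as $T\to\infty$,
\[
\sum_nV_j(n)y_n^{p'}=(1+o(1))\,\vartheta e^\phi\Lambda_j(p'),\qquad\kappa=O(T^{-2}\log T).
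\]
So for large $T$, Lemma \ref{onestep} shows that $\cH_j(\phi,b)$ implies $\cH_{j+1}(\phi',b')$ whenever
\begin{equation}\label{euler}
b'-b\ge(1+\gep)^2\,\frac{e^\phi\Lambda_j(p')}{\sd T},\qquad\phi'-\phi\ge\frac{b'\log\sm_j}{qT}+\frac{C\log T}{T^2}.
\end{equation}
The second condition ensures that the new scale $\sigma'$ satisfies $(\sigma')^{p'}\ge\sm_j\sigma^{p'}/(1-\kappa)$.

\emph{Iteration.} We have $\log\sm_j\to\ga\log R=q\Delta$ as $j\to\infty$. Using Lemma \ref{links}, fix $R$ and then $j_0$ so that, for $j\ge j_0$ and large $T$,
\[
\Lambda_j(p')\le(1+\gep)\sd\Delta,\qquad\log\sm_j\le(1+\gep)q\Delta.
\]
The first $j_0$ applications of \eqref{euler} give $\cH_j(o(1),o(1))$ for $j\le j_0$. For $j\ge j_0$, set
\[
x_j:=\gep+(1+\gep)^3(j-j_0)\Delta/T,\qquad\phi_j:=\Phi(x_j),\qquad b_j:=\Phi'(x_j),
\]
with $\Phi$ as in \eqref{Phi}. Let $J$ be the last index with $x_J\le s_*-\gep$. Since $\Phi'$ and $\Phi''=e^\Phi$ are increasing on $[0,s_*)$, for $j_0\le j<J$ we have
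\[
b_{j+1}-b_j\ge(1+\gep)^3e^{\phi_j}\Delta/T,\qquad\phi_{j+1}-\phi_j\ge(1+\gep)^3b_j\Delta/T.
\]
Moreover, $b_j\ge\Phi'(\gep)>0$ and $b_{j+1}=b_j+O(1/T)$. So \eqref{euler} holds at each step for large $T$. Since $\cH_{j_0}(\phi_{j_0},b_{j_0})$ holds, we obtain $\cH_j(\phi_j,b_j)$ for all $j_0\le j\le J$.

\emph{Conclusion.} The parameters $\phi$ and $b$ stay bounded up to level $J$. By \eqref{logrep} and $\cH_{j+1}$, each term in Lemma \ref{spine} is therefore at most $CT^{-2}$. As $J=O(T)$, the entropy at scale $N=R^J$ is $O(1/T)$. Lemma \ref{entropy} now gives $h_c(\gb)\le CTe^{-qJ\Delta}$, and hence
\[
\limsup_{\gb\to0+}\frac{\log h_c(\gb)}T\le-\frac{q(s_*-2\gep)}{(1+\gep)^3}.
\]
Letting $\gep\to0$ completes the proof.
\end{proof}

\end{document}
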